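\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{problem*}{Problem}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\ord}{\mathrm{ord}\,}
\newcommand{\Conj}{\mathrm{Conj}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}

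\begin{document}

\title[A natural basis for the McKay correspondence]{A natural basis for the McKay correspondence via collisions of branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Reid's problem of finding a natural basis, labelled by the conjugacy classes of $G$, for the rational cohomology of a polarised crepant resolution $Y$ of $\C^n/G$. The dimension $n$ and the finite group $G\subset SL(n,\C)$ are arbitrary, and the singularity need not be isolated. The basis is graded by age. It consists of the exceptional divisors in degree two, and it is Kaledin's basis when $G$ is symplectic. The proof deforms the chain complex of the arc space of $\C^n/G$ by letting branch points of a holomorphic disc collide with its centre. The deformed complex has the conjugacy classes as a basis of its generic cohomology, and every projective crepant resolution appears as one of its limits.
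\end{abstract}
\maketitle

\section{Introduction}

\subsection{The generalised McKay correspondence}
Let $G\subset SL(n,\C)$ be a finite subgroup acting on $V=\C^n$, and let
$$\pi:Y\to X=V/G$$
be a projective crepant resolution. Write the eigenvalues of $g\in G$ as $e^{2\pi i\alpha_j}$ with $0\leq\alpha_j<1$, and put\footnote{In \cite{McLean-Ritter} this number is called the age of $g^{-1}$.} $\age(g)=\sum\alpha_j$. We write $\Conj_k(G)$ for the set of conjugacy classes of age $k$. Those of age one are called \emph{junior}.

\begin{theorem}[Batyrev \cite{Batyrev}, Denef--Loeser \cite{DL2}]\label{Thm Batyrev}
$H^*(Y,\Q)$ vanishes in odd degrees, and $\dim H^{2k}(Y,\Q)=|\Conj_k(G)|$.
\end{theorem}

The proofs compare two values of an integral over a space of arcs, so they give no map between the two sides. Ito and Reid \cite[Conj.~1.1]{Ito-Reid}, \cite[Conj.~1.1]{Reid} asked for more.

\begin{problem*}
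Construct a natural basis of $H^*(Y)$ indexed by the conjugacy classes of $G$.
\end{problem*}

For $n=2$ the exceptional curves give the answer. In any dimension, Ito and Reid \cite{Ito-Reid} matched the junior classes with the exceptional divisors, and for $n=3$ they completed this to a basis by Poincar\'e duality. Kaledin \cite{Kaledin} solved the problem when $G$ preserves a complex symplectic form. McLean and Ritter \cite{McLean-Ritter} proved Theorem \ref{Thm Batyrev} for isolated singularities by Floer theory. Their labelling is not canonical, and they record the general problem as open. We solve it over $\Q$, for all $G$.

\subsection{Twisted arcs}
In coordinates that diagonalise $g$, the space of \textbf{$g$-twisted arcs} is
$$J^g=\{(t^{\alpha_1}f_1(t),\ldots,t^{\alpha_n}f_n(t)):\ f_j\in\C[\![t]\!]\}.$$
A twisted arc descends to an ordinary arc in $X$, and a generic one lifts to $Y$. This determines an irreducible subset of codimension $\age(g)$ in the jet spaces of $Y$ \cite{DL2}. Jet spaces retract onto $Y$, so we obtain a class
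$$c_g\in H^{2\,\age(g)}(Y,\Q).$$
The lifted arcs start on the centre of the monomial valuation of $g$, and $c_g$ is the class of this centre whenever it has codimension $\age(g)$. These centres are the cycles used by Ito--Reid and by Kaledin, and they also arise from the short arcs of Koll\'ar--N\'emethi \cite{Kollar-Nemethi}. One might hope that the $c_g$ always form a basis. They do not.

\begin{example}\label{Ex 1}
Let $G\cong\Z/5$ be generated by $g=\mathrm{diag}(\zeta,\zeta,\zeta^3)$, where $\zeta=e^{2\pi i/5}$. The junior elements $g,g^2$ give divisors $E_1\cong\mathbb{F}_3$ and $E_2\cong\P^2$, which meet in a line of $\P^2$. The elements of age two give
$$c_{g^3}=E_1E_2,\qquad c_{g^4}=E_2^2=-3E_1E_2.$$
Both centres lie in $E_2$, so no cycles supported on them can span the two-dimensional space $H^4(Y,\Q)$. A basis of that space is $E_1E_2$, $E_1^2$.
\end{example}

\subsection{The natural basis}
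Let $E_1,\ldots,E_r$ be the exceptional divisors. A \textbf{polarisation} of $Y$ is an ample rational divisor class $\omega$. It has a unique expression $\omega=-\sum\omega_iE_i$, and all $\omega_i$ are positive.

\begin{theorem}\label{Thm main}
Let $G\subset SL(n,\C)$ be any finite subgroup, and $(Y,\omega)$ any polarised crepant resolution of $\C^n/G$. The classes
$$b_g\in H^{2\,\age(g)}(Y,\Q),\qquad [g]\in\Conj(G),$$
of Definition \ref{Def basis} form a basis of $H^*(Y,\Q)$, with the following properties.
\begin{enumerate}
\item They depend on no choices, and on $\omega$ only through its ray. A linear isomorphism which identifies $(V,G,Y,\omega)$ with $(V',G',Y',\omega')$ identifies the two bases and their labels.
\item If the $c_g$ of age $k$ are linearly independent, then $b_g=c_g$ for all $g$ of age $k$. In particular $b_g$ is the exceptional divisor of $g$ when $g$ is junior, and the basis is Kaledin's when $G$ is symplectic.
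\end{enumerate}
\end{theorem}

The basis comes from a single complex which contains both sides of the correspondence. Scale $\omega$ to be integral and very ample. Let $\nu(g)$ be the order of contact of a generic $g$-twisted arc with $\sum\omega_iE_i$. Write $\Lambda=\Q[T]_{(T)}$ for the ring of rational functions regular at $T=0$.

\begin{theorem}\label{Thm complex}
There is a graded $\Q$-vector space $C^*$, with a differential
$$\dd=\sum_{d\in\N^r}a^d\,\partial_d\qquad\text{on}\qquad C^*\otimes\Q[a_1,\ldots,a_r]$$
and cocycles $[J^g]\in C^{2\,\age(g)}$, all of which are the same for every projective crepant resolution of $X$. Given $(Y,\omega)$, substitute $a_i=T^{-\omega_i}$.
\begin{enumerate}
\item The $[J^g]$ form a basis of the cohomology of $C^*\otimes\Q(T)$.
\item In degree $2k$ this cohomology contains a canonical $\Lambda$-lattice $\cL_k$, with a canonical isomorphism
$$\cL_k/T\cL_k\cong H^{2k}(Y,\Q).$$
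For $g$ of age $k$, the element $T^{-\nu(g)}[J^g]$ lies in $\cL_k$ and reduces to $c_g$.
\end{enumerate}
\end{theorem}

Thus $(Y,\omega)$ determines a lattice in $\Q(T)^{\Conj_k(G)}$, that is, a point of an affine Grassmannian. The affine Grassmannian is the group of based polynomial unitary loops. Concretely, by Lemma \ref{Lem loop} there is exactly one matrix of Laurent polynomials $U(T)$, indexed by $\Conj_k(G)$, such that
\begin{equation}\label{Eq U}
\cL_k=U(T)\cdot\Lambda^{\Conj_k(G)},\qquad U(T^{-1})^t\,U(T)=\mathrm{Id},\qquad U(1)=\mathrm{Id}.
\end{equation}

\begin{definition}\label{Def basis}
$b_g$ is the class of $\sum_h U_{hg}(T)\,[J^h]$ in $\cL_k/T\cL_k\cong H^{2k}(Y,\Q)$.
\end{definition}

\subsection{An outline of our proof}
Outside a set of infinite codimension, the arcs in $Y$, the arcs in $X$ and the twisted arcs modulo $G$ are the same set. Semialgebraic chains ignore subsets of lower dimension, so the three spaces share one group of chains $C^*$. What differs is the boundary operator, because the topologies differ.

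To compare the topologies we replace arcs by small holomorphic discs in $X$. Such a disc is branched at its centre and possibly at other points. Given a chain $c$ and $d\in\N^r$, consider the discs whose germ at the centre lies in $c$ and which have $d_i$ further simple branch points of the $i$-th junior type. We define $\partial_dc$ as the part of the boundary of this family on which all of these points have fallen into the centre. Distant branch points do not affect a collision, and this gives $\dd^2=0$.

At $a=0$ no extra branch points are allowed, so $\dd$ is the boundary operator of the twisted arcs. These form affine spaces, one for each conjugacy class. On the other hand, when a family of discs converges in $X$, the lifts to $Y$ either converge or form a bubble in the exceptional locus. A bubble costs a positive power of $T$. So after rescaling, the limit of $\dd$ as $T\to0$ is the boundary operator of the arcs in $Y$. Both limits have only even cohomology, which forces the cohomology to be locally free at both ends.

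The discs are treated in a finite-dimensional algebraic model. No virtual classes or perturbations are needed, and isolated singularities play no special role.

\begin{example}\label{Ex 2}
In Example \ref{Ex 1}, take $\omega=-E_1-E_2$, and write $A=[J^{g^3}]$ and $B=[J^{g^4}]$. Let $W$ be the cycle of arcs with contact of order two along $E_1$. Section \ref{Sec abelian} gives the relation
$$5W+3a_1A+a_2B=0.$$
The elements $T^{-2}A$, $T^{-2}B$, $T^{-2}W$ of $\cL_2$ reduce to $E_1E_2$, $E_2^2$, $E_1^2$. So $\cL_2$ is spanned by $T^{-2}A$ and $T^{-3}(3A+B)=-5T^{-2}W$. Hence $U=T^{-3}P+T^{-2}(\mathrm{Id}-P)$, where $P$ is the orthogonal projection onto $3A+B$, and
$$b_{g^3}=E_1E_2-\tfrac32E_1^2,\qquad b_{g^4}=E_2^2-\tfrac12E_1^2.$$
\end{example}

\subsection{Naturality of the basis}
The Problem does not come with a definition of ``natural''. Our meaning is the one in Theorem \ref{Thm main}: one geometric construction for all $G$, free of choices, which returns the cycles $c_g$ in every degree where they work. The basis is rational, and need not be integral. For $n=3$ it need not agree in degree four with the basis that Ito and Reid obtain by duality.

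\begin{remark}
We do not claim that the basis is independent of $\omega$. However, the nef cone of $Y$ is rational polyhedral, by the relative cone theorem \cite[Thm.~3.25]{Kollar-Mori}. The sum of the primitive generators of its extremal rays is a canonical polarisation, and it gives a basis depending on $Y$ alone.
\end{remark}

\begin{remark}
For isolated singularities, the isomorphism $SH_+^{*-1}(Y)\cong H^*(Y)$ of \cite{McLean-Ritter} transports the $b_g$ to a natural basis of positive symplectic cohomology in characteristic zero. We do not compare it with the Reeb orbits proposed there, or with the Floer filtrations of Ritter--\v{Z}ivanovi\'c \cite{RZ}.
\end{remark}

\begin{remark}
Several ingredients are borrowed. The comparison of arcs with twisted arcs is due to Denef--Loeser \cite{DL1,DL2}; see also Yasuda \cite{Yasuda}. Our model for discs is a version of Drinfeld's proof \cite{Drinfeld} of the Grinberg--Kazhdan theorem \cite{GK}. Its product structure is a factorisation structure in the sense of Beilinson--Drinfeld \cite{BD}. The idea of reaching birational Calabi--Yau manifolds from one deformed complex is that of McLean \cite{McLean}, in Floer theory. For abelian $G$ our relations are those of Batyrev's ring \cite{BatyrevToric}. The differential $\dd$ on chains of arcs, and the resulting basis, are to our knowledge new.
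\end{remark}

\section{Proofs}

Since $X$ is $\Q$-factorial, $E=\bigcup E_i$ is the whole exceptional locus, and it equals $\pi^{-1}(\mathrm{Sing}\,X)$. As $\omega$ is very ample, generators $\varphi_0,\ldots,\varphi_s$ of the ideal $I=\pi_*\cO_Y(-\sum\omega_iE_i)$ embed $Y$ in $X\times\P^s$, and $I\cdot\cO_Y=\cO_Y(-\sum\omega_iE_i)$. We write $\omega\cdot d=\sum\omega_id_i$. Our conventions on chains are in Appendix A.

\subsection{Chains on spaces of arcs}
Let $J_MY=Y(\C[t]/t^M)$, and let $J^g_M\cong\C^{nM}$ be obtained from $J^g$ by reducing the $f_j$ modulo $t^M$. Let $C^k(JY)$ be the direct limit, under pull-back, of the spaces of semialgebraic chains of real codimension $k$ in $J_MY$. Define $C^k(J^g)$ in the same way, and put
$$C^*_{\mathrm{orb}}=\bigoplus_{[g]\in\Conj(G)}C^{*-2\,\age(g)}(J^g)^{C_G(g)}.$$
By Poincar\'e duality, the cohomology of $C^*(JY)$ is $H^*(Y,\Q)$. The cohomology of $C^*_{\mathrm{orb}}$ has the fundamental chains $[J^g]$ as a basis.

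For a non-zero function $\delta$ on $X$, the codimension of $\{\ord\delta\geq m\}$ in $JY$ or in $J^g$ tends to infinity with $m$ \cite[\S4]{DL1}. So a chain of degree $k$ is a finite sum $c=\sum c_m$ with $\ord\delta=m$ on $c_m$, and $m$ is bounded in terms of $k$.

\subsection{A finite-dimensional model for discs}\label{Sec model}
Choose a finite map $w=(w_1,\ldots,w_n):X\to\C^n$ and a function $y\in\C[X]$ which generates $\C(X)$ over $\C(w)$. Let $R(w,y)$ be the minimal polynomial of $y$, and put
$$\delta=\partial R/\partial y\in\C[X].$$
Then $X$ is the normalisation of $\{R=0\}$. Over $\{\delta\neq0\}$ the two coincide, and $X$, $Y$, $V$ are all \'etale over $\C^n$. Define $\jmath\in\C[X]$ by
$$dw_1\wedge\cdots\wedge dw_n=\jmath\;dx_1\wedge\cdots\wedge dx_n.$$
It divides a power of $\delta$.

Let $p\in\C[t]$ be monic of degree $m$. Put $q=tp$ in the \emph{pointed} case, and $q=p$ in the \emph{unpointed} case, where we also require $p(0)\neq0$. Let
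$$A_q=\varprojlim\C[t]/q^N=\prod_{q(\tau)=0}\C[\![t-\tau]\!].$$
A \textbf{formal disc} of degree $m$ is a pair $(p,u)$ with $u:\mathrm{Spec}\,A_q\to X$ and $\delta(u)\in pA_q^\times$. For $N\geq3$, its \textbf{class} is the triple
$$(p,\ w\bmod q^N,\ y\bmod q^2).$$
Let $\cD^N_m$ and $\cU^N_m$ be the sets of pointed and unpointed classes. The \textbf{central fibre} $\cJ^N_m\subset\cD^N_m$ is given by $p=t^m$. It consists of the classes of arcs with $\ord\delta=m$.

\begin{lemma}\label{Lem Newton}
Suppose $w\in A_q^n$ and $\tilde y\in A_q$ satisfy $R_y(w,\tilde y)\in pA_q^\times$ and $R(w,\tilde y)\in pq^2A_q$. Then there is a unique formal disc $(p,u)$ with $w(u)=w$ and $y(u)\equiv\tilde y\bmod q^2$. Hence $\cD^N_m$ and $\cU^N_m$ are locally closed algebraic subsets of affine spaces, and raising $N$ by one multiplies them by $\C^{n\deg q}$.
\end{lemma}
\begin{proof}
Put $y=\tilde y+q^2\eta$. After division by $pq^2$, the equation $R=0$ reads
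\begin{equation}\label{Eq Newton}
\frac{R(w,\tilde y)}{pq^2}+\frac{R_y(w,\tilde y)}{p}\,\eta+\frac{q^2}{p}\,\eta^2Q(\eta)=0,
\end{equation}
with $Q$ a polynomial. The coefficient of $\eta$ is a unit and $q^2/p\in qA_q$, so there is a unique solution. It lifts uniquely to the normalisation $X$. The two hypotheses involve only $w\bmod q^3$ and $\tilde y\bmod q^2$, which gives the last sentence.
\end{proof}

The Chinese remainder theorem gives the \textbf{factorisation property}. Near a class for which $p$ vanishes to order $m'$ at $0$, we separate the roots of $p$ near $0$ from the others, and obtain a local analytic isomorphism
\begin{equation}\label{Eq fact}
\cD^N_m\cong\cD^N_{m'}\times\cU^N_{m-m'}.
\end{equation}
The locus where the order at $0$ is exactly $m'$ is globally $\cJ^N_{m'}\times\cU^N_{m-m'}$. Likewise $\cU^N_m$ is locally a product over the distinct roots of $p$.

At each root $\tau$ of $q$, a formal disc has a unique lift to $Y$. It also has a twisted lift $((t-\tau)^{\alpha_j}f_j)_j$ to $V$, unique up to $G$, with some \emph{monodromy} $g$. In both cases the lift is a vector $f\in\C[\![t-\tau]\!]^n$; for $Y$ we use local coordinates. Since $\pi$ is crepant,
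\begin{equation}\label{Eq Jac}
\det\frac{\partial w}{\partial f}=\jmath(u)\cdot\text{unit}\quad\text{on }Y,\qquad\qquad
\det\frac{\partial w}{\partial f}=\jmath(u)\,(t-\tau)^{\age(g)}\quad\text{on }V.
\end{equation}
Fix $K\geq2$ such that these determinants always divide $q^K$, and $\delta^K\in I$. From now on $N\geq3K$.

\begin{lemma}\label{Lem lifts}
Formal discs in the same class have the same monodromies, and their lifts agree modulo $q^{N-K}$ (up to $G$, in the case of $V$).
\end{lemma}
\begin{proof}
Let $u,u'$ be in the same class, and let $f$ lift $u$. By \eqref{Eq Jac} and Hensel's lemma there is $f'\equiv f\bmod q^{N-K}$ with $w(f')=w(u')$. It lifts $u'$, by the uniqueness in Lemma \ref{Lem Newton}.
\end{proof}

So a class determines the total orders of vanishing
$$\nu=\sum_\tau\mathrm{ord}_\tau\,u^*I,\qquad e=\sum_\tau\mathrm{ord}_\tau\,\jmath(u).$$
A pointed class also determines the $M$-jet at $0$ of its lift, for $M\leq N-K$. We denote this jet by $\kappa$.

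\subsection{Holomorphic discs}
Let $\gamma$ be a convergent arc in $X$ with $\ord\delta(\gamma)=m$. Choose a small disc $\Delta$ about $0$, on whose closure $\delta(\gamma)$ has no other zero. Let $\cO$ be the Banach algebra of bounded holomorphic functions on $\Delta$, and let $\cB$ be the space of bounded holomorphic maps $\Delta\to X$. For $u\in\cB$ near $\gamma$, the zeros of $\delta(u)$ define a monic polynomial $p$ of degree $m$, so $u$ has a class $[u]\in\cD^N_m$. Let $h(u)\in\cO^n$ be the quotient in the Weierstrass division of $w(u)$ by $q^N$.

\begin{lemma}\label{Lem product}
The map $u\mapsto([u],h(u))$ is a homeomorphism from a neighbourhood of $\gamma$ in $\cB$ onto an open subset of $\cD^N_m\times\cO^n$. Its inverse extends to a holomorphic map on an open subset of the product of $\cO^n$ with the affine space containing $\cD^N_m$.
\end{lemma}
\begin{proof}
Weierstrass division is holomorphic in all its data, so the map is continuous. Conversely, $([u],h)$ determines $w$ and $\tilde y$, and we solve \eqref{Eq Newton} for $\eta\in\cO$. At $\gamma$ the derivative in $\eta$ is the unit $\delta(\gamma)/t^m$, so the implicit function theorem applies. Any other function on $X$ is a polynomial in $w,y$ divided by a power of $\delta$, so it is recovered by one more division. Reading each exact division as a Weierstrass quotient gives the holomorphic extension.
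\end{proof}

Now let $\xi\in\cJ^N_m$ have monodromy $g$, and put $D=N(m+1)$. Define
$$B_Y=\{\nu=\nu(\xi)\},\qquad B_V=\{\text{classes with trivial monodromy at every }\tau\neq0\}.$$
Let $Z$ stand for $Y$ or $V$, and write $J_M$ for $J_MY$ or $J^g_M$ accordingly. Choose a lift $f$ of $\xi$ to $Z$. By truncating, we may take it to be a polynomial of degree $<D$. Polynomials of degree $<D$ close to $f$ form an open subset $S\subset J_D$. Taking the class of the corresponding holomorphic disc defines $\Theta:S\to\cD^N_m$.

\begin{lemma}\label{Lem local}
Near $\xi$, the function $e$ is constant, $\nu\leq\nu(\xi)$, and $B_Z$ is a closed complex submanifold with
$$\dim B_Y=nD-e,\qquad\dim B_V=nD-e-\age(g).$$
The maps $\Theta:S\to B_Z$ and $\kappa:B_Z\to J_M$ are holomorphic submersions.
\end{lemma}
\begin{proof}
Let $\gamma$ be the image of $f$ in $X$, and represent the classes near $\xi$ by discs $u$ near $\gamma$, using Lemma \ref{Lem product}. Then $e$ is constant by Rouch\'e's theorem. We claim that $[u]\in B_Z$ exactly when $u$ has a lift $f'\in\cO^n$ close to $f$, and that $f'\to f$ as $u\to\gamma$.

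For $Y$, say $\ord\varphi_0(\gamma)=\nu(\xi)$, and shrink $\Delta$ so that $\varphi_0(\gamma)$ has no other zero. Then $\varphi_0(u)$ has $\nu(\xi)$ zeros. So $\nu(u)\leq\nu(\xi)$, with equality exactly when all $\varphi_i(u)/\varphi_0(u)$ are holomorphic. These ratios give the lift. They converge near $\partial\Delta$, hence on $\Delta$ by the maximum principle.

For $V$, the disc $u$ stays in $\{\delta\neq0\}$ near $\partial\Delta$. There it has a multivalued lift close to that of $\gamma$, with monodromy $g$. This lift continues over $\Delta\setminus0$ exactly when $[u]\in B_V$. It is then bounded, so it has the form $(t^{\alpha_j}f_j')_j$ with $f'\in\cO^n$, and the maximum principle applies again. This proves the claim.

Replacing $f'$ by its remainder modulo $q^N$ does not change its class. The remainder has degree $<D$, and it tends to $f$ as $u\to\gamma$. So $\Theta$ maps every neighbourhood of $f$ onto a neighbourhood of $\xi$ in $B_Z$.

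The tangent space of $S$ at any point is $\cO^n/q^N\cO^n$. A vector $v$ in the kernel of $d\Theta$ satisfies $dw(v)\in q^N\cO^n$. Conversely, this condition gives $v\in q^2\cO^n$ by \eqref{Eq Jac}, so $v$ changes neither $p$ nor $y\bmod q^2$. Hence the rank of $d\Theta$ is $nD$ minus the number of zeros of $\det(\partial w/\partial f)$. By \eqref{Eq Jac} this rank is the stated constant. The constant rank theorem shows that $B_Z$ is a submanifold and $\Theta$ a submersion onto it. Finally, $\kappa\circ\Theta$ is truncation of jets, so $\kappa$ is a submersion too.
\end{proof}

The same proof applies to unpointed classes at a single root, with $D=Nm$; for $V$ we need it only with trivial monodromy. By factorisation, $e$ is locally constant everywhere, $\nu$ is upper semicontinuous, and each level set of $\nu$ is a complex manifold.

\subsection{The complex}
The \textbf{degree} of a chain of real dimension $\ell$ on $\cD^N_m$ or $\cU^N_m$ is
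$$2(nN\deg q-e)-\ell.$$
It is unchanged by pull-back to a higher $N$, and it is additive under \eqref{Eq fact}. Let $C^k$ be the direct sum over $m$ of the direct limit over $N$ of the chains of degree $k$ on $\cJ^N_m$.

\begin{proposition}\label{Prop ident}
Pull-back by $\kappa$ gives isomorphisms of graded vector spaces
$$C^*(JY)\cong C^*\cong C^*_{\mathrm{orb}}.$$
\end{proposition}
\begin{proof}
Split $\cJ^N_m$ according to the value of $\nu$ in the case of $Y$, and according to the monodromy in the case of $V$. Take $M>m$. Locally, each piece is the preimage of $\{\ord\delta=m\}$ under the submersion $\kappa:B_Z\to J_M$. So $\kappa^*$ is defined, and it preserves degrees by Lemma \ref{Lem local}. For $V$ the map $\kappa$ is defined only up to $C_G(g)$, which is enough to pull back invariant chains.

In the other direction, let $\theta$ send a jet in $\{\ord\delta=m\}\subset J_D$ to its class in $\cJ^N_m$. Locally $\theta$ is the restriction of the submersion $\Theta$ to the preimage of the central fibre, so $\theta^*$ is also defined. At suitable levels, $\kappa\circ\theta$ and $\theta\circ\kappa$ are truncation maps. Thus $\kappa^*$ and $\theta^*$ are mutually inverse on the direct limits.
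\end{proof}

We identify these three spaces. In particular, only finitely many $m$ occur in each degree.

Say that a class has \textbf{type} $d\in\N^r$ if, at points $\tau\neq0$, its lift to $Y$ meets $E$ only transversally and at smooth points of $E$, and meets $E_i$ exactly $d_i$ times. Let $\Gamma_d\subset\cU^N_m$ be the constructible set of classes of type $d$. It is open in the manifold $\{\nu=\omega\cdot d\}$, so its fundamental chain $[\Gamma_d]$ is a cycle of degree $0$. For $c\in C^*$, define a chain on each $\cD^N_m$ by
$$\lb c,d\rb=\sum_{m'\leq m}c_{m'}\times[\Gamma_d],$$
where the $m'$-th term lies on $\cJ^N_{m'}\times\cU^N_{m-m'}$. It has the same degree as $c$.

\begin{definition}
$\partial_dc\in C^*$ is the sum, over all $m$, of the part of $\partial\lb c,d\rb$ which lies on the central fibre $\cJ^N_m$. We put $\dd=\sum_da^d\partial_d$.
\end{definition}

Each $\partial_d$ has degree one. A class of type $d$ has $\sum d_i\leq m$, so $\dd c$ is a finite sum.

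\begin{proposition}\label{Prop square}
We have
\begin{equation}\label{Eq boundary}
\partial\lb c,d\rb=\sum_{d'+d''=d}\lb\partial_{d'}c,d''\rb.
\end{equation}
Consequently $\dd^2=0$. Moreover $\dd c=0$ for every complex algebraic chain $c$, and in particular for $c=[J^g]$.
\end{proposition}
\begin{proof}
Work near a point of $\cJ^N_{m'}\times\cU^N_{m-m'}$. Under \eqref{Eq fact}, the intersections with $E$ split into those near $0$ and the rest, so
$$\lb c,d\rb=\sum_{d'+d''=d}\lb c,d'\rb\times[\Gamma_{d''}].$$
As $[\Gamma_{d''}]$ is a cycle, the boundary is $\sum\partial\lb c,d'\rb\times[\Gamma_{d''}]$. Its part on $\cJ^N_{m'}\times\cU^N_{m-m'}$ is $\sum(\partial_{d'}c)_{m'}\times[\Gamma_{d''}]$. This is \eqref{Eq boundary}.

Apply $\partial$ to \eqref{Eq boundary} and take the part on the central fibres. This gives $\sum_{d'+d''=d}\partial_{d''}\partial_{d'}c=0$ for every $d$. If $c$ is algebraic, then so is $\lb c,d\rb$, and its boundary vanishes.
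\end{proof}

\subsection{The two limits}
Let $C^*_{(k)}\subset C^*$ consist of the chains on which $\nu=k$, so that $C^*=\bigoplus_kC^*_{(k)}$.

\begin{lemma}\label{Lem pullback}
\begin{enumerate}
\item For $c\in C^*_{(k')}$, on the manifold $\{\nu=k\}\subset\cD^N_m$ we have
$$\kappa^*c=\sum_{\omega\cdot d=k-k'}\lb c,d\rb.$$
\item For $c\in C^*$, on $B_V$ near any point of the central fibre we have $\kappa^*c=\lb c,0\rb$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $c=c_{m'}$. Then $\kappa^*c$ lies on the locus where $p$ has order $m'$ at $0$. Under \eqref{Eq fact} the manifold in question is locally a product $B'\times B''$, and $\kappa$ factors through $B'$. So $\kappa^*c=c\times[B'']$.

By the unpointed Lemma \ref{Lem local}, polynomial discs map submersively onto $B''$. A generic polynomial disc in $Y$ is transverse to $E$ and misses its singular locus. So in (1), $[B'']$ is the sum of the $[\Gamma_d]$ with $\omega\cdot d=k-k'$. A generic polynomial disc in $V$ misses the fixed subspaces of all $g\neq1$, because they have codimension at least two. So in (2), $[B'']=[\Gamma_0]$.
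\end{proof}

\begin{proposition}\label{Prop limits}
\begin{enumerate}
\item $\partial_0$ is the boundary operator of $C^*_{\mathrm{orb}}$.
\item $\partial_d$ maps $C^*_{(k')}$ into $\bigoplus_{k\geq k'+\omega\cdot d}C^*_{(k)}$. The sum over $d$ of its components with $k=k'+\omega\cdot d$ is the boundary operator of $C^*(JY)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Work near a point $\xi$ of a central fibre.

(1) The chain $\lb c,0\rb$ lies on the closed submanifold $B_V$, where it equals $\kappa^*c$. Its boundary is therefore $\kappa^*\partial c$. The part of this on the central fibre is the component of $\partial c$ with $\ord\delta=m$.

(2) Let $k=\nu(\xi)$. On $\lb c,d\rb$ we have $\nu=k'+\omega\cdot d$, whereas $\nu\leq k$ near $\xi$. This gives the first claim. The chains for which equality holds lie on $B_Y$ and add up to $\kappa^*c$, so we conclude as in (1).
\end{proof}

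\subsection{Independence of choices}

\begin{proposition}\label{Prop indep}
The complex $(C^*,\dd)$ is the same for all $Y$. For a given $Y$, the operators $\partial_d$ on $C^*(JY)$ do not depend on the choice of $(w,y)$.
\end{proposition}
\begin{proof}
The resolution enters only through the chains $[\Gamma_d]$. Consider the irreducible algebraic chains of degree two whose arcs start in $\mathrm{Sing}\,X$. In $C^*(JY)$ they are the cycles of arcs starting on one of the $E_i$. In $C^*_{\mathrm{orb}}$ they are the $[J^h]$ with $h$ junior, as fixed subspaces have codimension at least two. So Proposition \ref{Prop ident} matches $E_i$ with a junior class $h_i$, which recovers the bijection of \cite{Ito-Reid}. Up to sets of lower dimension, an arc transverse to $E_i$ is a generic $h_i$-twisted arc. This describes $[\Gamma_d]$ without reference to $Y$.

Now take two choices of $(w,y)$, distinguished by indices $1$ and $2$. Let $\gamma$ be a convergent arc on which $\delta_1\delta_2$ does not vanish identically, and take $N_1\gg N_2\gg0$. Near $\gamma$, Lemma \ref{Lem product} gives two product structures
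$$\cD_1\times\cO^n\cong\cB\cong\cD_2\times\cO^n,$$
where $\cD_i$ is the space of classes at level $N_i$. Identify $\cD_1$ with the slice $\{h_1=h_1(\gamma)\}\subset\cB$, and let $\Psi:\cD_1\to\cD_2$ be the restriction of the projection to $\cD_2$.

We claim that $\Psi$ is locally a projection with complex fibres. At $\gamma$, the tangent space $L_i$ to the fibre of $\cB\to\cD_i$ consists of the variations of $w^{(i)}$ divisible by $t^{N_i(m_i+1)}$. Along $\gamma$ the matrix $\partial w^{(2)}/\partial w^{(1)}$ is meromorphic, and it is holomorphic and invertible away from $0$. So for $N_1\gg N_2$, the space $L_1$ is contained in $L_2$ with finite codimension. The derivative of $h_1$ is an isomorphism on $L_1$. On $L_2$ it is therefore surjective with finite-dimensional kernel. The implicit function theorem, applied to the holomorphic extension in Lemma \ref{Lem product}, proves the claim.

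The map $\Psi$ preserves $\kappa$, $\nu$ and the type, since these are properties of the disc itself. It restricts to a holomorphic submersion on each manifold $\{\nu=k\}$. By Lemma \ref{Lem pullback}(1), $\lb c,d\rb$ is the part of $\kappa^*c$ of type $d$. Hence
$$\Psi^*\lb c,d\rb_2=\lb c,d\rb_1\qquad\text{for all }c,d.$$
Take boundaries and use \eqref{Eq boundary}. By induction on $d$, the difference $c'=\partial^{(1)}_dc-\partial^{(2)}_dc$ satisfies $\lb c',0\rb_1=0$ near $\gamma$. If $c'$ were non-zero, taking $\gamma$ generic in its support would contradict this.
\end{proof}

\subsection{Proof of Theorems \ref{Thm complex} and \ref{Thm main}}
Substitute $a_i=T^{-\omega_i}$, and let $\Lambda_\infty=\Q[T^{-1}]_{(T^{-1})}$. Inside $C^*\otimes\Q(T)$ consider
$$C^*_\infty=C^*\otimes\Lambda_\infty,\qquad C^*_0=\bigoplus_kT^{-k}C^*_{(k)}\otimes\Lambda.$$
By Proposition \ref{Prop limits} and the positivity of the $\omega_i$, both are subcomplexes, and
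$$C^*_\infty/T^{-1}C^*_\infty=C^*_{\mathrm{orb}},\qquad C^*_0/TC^*_0=C^*(JY).$$

Both have finitely generated cohomology in each degree. To see this, filter them by the pair $(m,\nu)$, ordered lexicographically. The differential does not decrease $m$. Its part preserving $m$ is the ordinary boundary operator of $\cJ^N_m$, which does not decrease $\nu$. So each graded piece computes the Borel--Moore homology of an algebraic variety, and finitely many pieces occur in each degree.

Neither reduction has odd cohomology; for $Y$ this is Theorem \ref{Thm Batyrev}. The long exact sequence of multiplication by $T$ shows that $H^{\mathrm{odd}}(C_0^*)/T=0$. So $H^{\mathrm{odd}}(C^*_0)=0$ by Nakayama's lemma. The same sequence then shows that
$$\cL_k:=H^{2k}(C^*_0)$$
is torsion-free, with $\cL_k/T\cL_k=H^{2k}(Y,\Q)$. In the same way, $H^*(C^*_\infty)$ is free over $\Lambda_\infty$, and the cocycles $[J^g]$ are a basis of it. Tensoring with $\Q(T)$ gives Theorem \ref{Thm complex}(1), and exhibits $\cL_k$ as a lattice.

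In $C^*(JY)$, the chain $[J^g]$ is the fundamental chain of an irreducible set of arcs on which $\nu=\nu(g)$ generically. So $T^{-\nu(g)}[J^g]$ reduces to $c_g$. By Proposition \ref{Prop indep} no choices remain, and Theorem \ref{Thm complex} follows.

By \eqref{Eq U} the columns of $U$ are a basis of $\cL_k$, so the $b_g$ are a basis of $H^{2k}(Y,\Q)$. A linear isomorphism transports one choice of $(w,y)$ to another, so it respects the basis by Proposition \ref{Prop indep}. Replacing $\omega$ by $l\omega$ replaces $U(T)$ by $U(T^l)$ and leaves the $b_g$ unchanged. This proves Theorem \ref{Thm main}(1).

Suppose the $c_g$ of age $k$ are independent. By Nakayama's lemma the $T^{-\nu(g)}[J^g]$ generate $\cL_k$. So $U=\mathrm{diag}(T^{-\nu(g)})$ and $b_g=c_g$. For $k=1$ the classes $[E_i]$ are independent by the negativity lemma \cite[Lemma 3.39]{Kollar-Mori}. For symplectic $G$, Kaledin \cite{Kaledin} proved that the centres of the monomial valuations have codimension $\age(g)$ and that their classes form a basis. This proves Theorem \ref{Thm main}(2). \qed

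\subsection{The relations for abelian groups}\label{Sec abelian}
This subsection is used only in Example \ref{Ex 2}. Let $G$ be diagonal, and let $v_1,\ldots,v_r$ be the vectors $(\alpha_j)$ of its junior elements. For $v\in\Z^n+\sum_g\Z\,\alpha(g)$ with non-negative entries, let $[v]$ be the algebraic chain of arcs with $x_j=t^{v_j}\cdot\text{unit}$.

Let $x^\mu$ be an invariant Laurent monomial, and let $c\subset[v]$ be the real hypersurface on which the leading coefficient of $x^\mu$ is positive. Discs with germ in $[v]$ have the form
$$x_j=t^{v_j}\prod_l(t-\tau_l)^{v^{(l)}_j}\cdot\text{unit},$$
where each $v^{(l)}$ is a junior vector $v_i$ or a standard basis vector $e_j$. The leading coefficient of $x^\mu$ at $0$ is $\prod_l(-\tau_l)^{\langle\mu,v^{(l)}\rangle}$ times a unit. So the boundary of $\lb c,d\rb$ lies on the divisors $\tau_l=0$, with multiplicities $\langle\mu,v^{(l)}\rangle$ up to one overall sign. In cohomology this gives
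$$\sum_j\mu_j\,[v+e_j]+\sum_ia_i\,\langle\mu,v_i\rangle\,[v+v_i]=0.$$
In Example \ref{Ex 2} we have $v_1=\frac15(1,1,3)$ and $v_2=\frac15(2,2,1)$, with $A=[v_1+v_2]$, $B=[2v_2]$ and $W=[2v_1]=[v_2+e_3]$. Taking $v=v_2$ and $x^\mu=x_3^5$ gives the stated relation.

\section{Appendix A: Semialgebraic chains}
Let $P$ be a locally compact semialgebraic set. An \textbf{$\ell$-chain} on $P$ is a class in the Borel--Moore homology $H^{BM}_\ell(F\setminus F',\Q)$, where $F'\subset F\subset P$ are closed semialgebraic sets with $\dim F\leq\ell$ and $\dim F'<\ell$. We pass to the direct limit over $(F,F')$. Concretely, a chain is a finite rational combination of oriented $\ell$-dimensional semialgebraic submanifolds, up to subsets of lower dimension. The boundary $\partial$ is the connecting homomorphism. By triangulation, chains compute $H^{BM}_*(P,\Q)$; see \cite{Borel-Haefliger} and \cite[\S9.2]{KS}. We use three facts.
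\begin{enumerate}
\item For a finite semialgebraic partition of $P$, a chain is uniquely the sum of its parts on the pieces.
\item The operator $\partial$ is local and invariant under homeomorphisms. It commutes with pull-back along any map which is locally a projection $P\times\C^\rho\to P$, where the fibres carry their complex orientation. Such pull-backs are functorial.
\item A complex algebraic subset of pure dimension, or a dense constructible part of one, defines a chain with zero boundary. Taking the product with such a chain commutes with $\partial$.
\end{enumerate}

\section{Appendix B: Lattices and unitary loops}
The following is the Beurling--Lax theorem for lattices, as in Pressley--Segal \cite[Ch.~8]{PS}. We include the proof because we need it over $\Q$.

\begin{lemma}\label{Lem loop}
For every $\Lambda$-lattice $\cL\subset\Q(T)^s$ there is a unique $s\times s$ matrix $U$ over $\Q[T^{\pm1}]$ such that $\cL=U\Lambda^s$, $U(T^{-1})^tU(T)=\mathrm{Id}$ and $U(1)=\mathrm{Id}$.
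\end{lemma}
\begin{proof}
Give $\Q[T^{\pm1}]^s$ the inner product for which the vectors $T^je_i$ are orthonormal, and let $L=\cL\cap\Q[T^{\pm1}]^s$. For large $M$,
$$T^M\Q[T]^s\subset TL\subset L\subset T^{-M}\Q[T]^s.$$
So the orthogonal complement $H$ of $TL$ in $L$ maps isomorphically onto $L/TL=\cL/T\cL$, and it has dimension $s$.

For $f,f'\in H$ we have $\langle f,T^jf'\rangle=0$ for all $j\neq0$. This says that $f(T^{-1})^tf'(T)$ is the constant $\langle f,f'\rangle$. So evaluation at $T=1$ is an isometry $H\to\Q^s$. The preimages of the $e_i$ are the columns of the required $U$.

If $U'$ is another solution, then $U^{-1}U'$ and its inverse are Laurent polynomials which are regular at $T=0$. By unitarity they are also regular at $T=\infty$. So $U^{-1}U'$ is constant, and equal to its value $\mathrm{Id}$ at $T=1$.
\end{proof}

\end{document}
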